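\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\e}{\varepsilon}

\title{Critical aggregation fronts with hyperuniform initial data:\\
a $t^{3/4}$ law and a sharp explosion threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a front on the half line which advances by one unit for each particle it absorbs, driven by independent random walks or Brownian motions at the critical density one. When the initial number of particles in $(0,x]$ fluctuates on the scale $x^\gamma$ with $\gamma>1/3$, Dembo and Tsai showed that the front grows like $t^{1/(1+\gamma)}$, with a limit determined by the initial data. We treat the range $\gamma\leq1/3$, which was left open and which includes the configuration with one particle per site. For periodic data, and for stationary data with $\gamma<1/3$, the front is almost surely asymptotic to $\frac{2\sqrt2}{3}(\pi t)^{3/4}$. At $\gamma=1/3$ the scaling limit is described by an ordinary differential equation which combines the initial and the dynamical fluctuations. We also find the sharp constant $a_c$ such that an initial surplus exceeding $a_cx^{1/3}$ particles, to leading order, forces the front to explode.
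\end{abstract}

\tableofcontents

\section{Introduction}

Place infinitely many particles on the positive half line and let them diffuse independently. To their left is a front, started at the origin, which swallows every particle that it meets and advances by one unit for each particle swallowed. An advance may carry the front over further particles, so a single contact can set off a long cascade. At density one the particles supply just enough mass to fill the line, and the motion of the front is decided by fluctuations.

We work with two versions of this model at once. In the lattice model, $X$ is a rate one simple symmetric random walk on $\Z$. In the Brownian model, $X$ is a standard Brownian motion. In both cases $X_0=0$ and $\E(X_t^2)=t$. Particles start from points
$$0<x_1\leq x_2\leq\dots,$$
which are integers in the lattice model. We assume throughout that $N(x)=\#\{i\geq1:x_i\leq x\}$ grows at most polynomially. The initial configuration is deterministic unless stated otherwise, and when it is random it is independent of the motion. Given independent copies $X^i$ of $X$, the front $R$ starts from $R_0=0$ and satisfies
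\begin{align}
&Y^i_t=x_i+X^i_t,\nonumber\\
&\tau_i=\inf\{t\geq0:Y^i_t\leq R_t\},\label{model}\\
&R_t=\min\big\{k\in\Z:\ k\geq R_{t^-},\ \#\{i\geq1:\tau_i<t\textrm{ or }Y^i_t\leq k\}\leq k\big\}.\nonumber
\end{align}
Thus $R$ waits until a surviving particle reaches it, and then makes the smallest jump which restores the identity
\begin{equation}\label{balance}
R_t=\#\{i\geq1:\tau_i\leq t\}.
\end{equation}
Only finitely many particles visit a given half line $(-\infty,x]$ in bounded time, so $R$ can be constructed one jump at a time. If a jump is infinite, or if the jump times accumulate, we say that the front \emph{explodes}, and set $R=\infty$ from then on.

The lattice model is the frictionless growth model of Dembo and Tsai \cite{DT}, and the Brownian model is that of \cite{MZ,BFH}. We describe the initial data through its \emph{deficit}
$$F(x)=x-N(x),\qquad x\geq0.$$

\subsection{The Stefan problem at critical density}

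On diffusive scales the density $u$ of surviving particles is described by the supercooled Stefan problem
$$\partial_tu=\tfrac12\partial_{xx}u\ \textrm{ for }x>r_t,\qquad u(t,r_t)=0,\qquad \dot r_t=\tfrac12\partial_xu(t,r_t).$$
A constant initial density less than one gives a front proportional to $\sqrt t$, with a constant that diverges as the density approaches one. There are also travelling waves $1-e^{-2v(x-vt)}$, whose total shortfall from density one is $1/(2v)$. This suggests that a front which meets a deficit $F(x)>0$ should spend time $2F(x)$ per unit length there.

Dembo and Tsai proved a theorem of this form. Suppose that $n^{-\gamma}F(n\,\cdot)$ converges in distribution to a continuous process $f$, where $1/3<\gamma<1$. Under tail and non-degeneracy assumptions, they show that $R_{n^{1+\gamma}t}/n$ converges to the inverse of
$$x\mapsto2\int_0^xf(y)_+dy.$$
Independent initial occupation numbers correspond to $\gamma=1/2$ and give growth of order $t^{2/3}$.

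The restriction on $\gamma$ is not technical. As observed in \cite{DT}, it ensures that the initial fluctuations dominate those created by the motion of the particles. The range $\gamma\leq1/3$, where a different behaviour is to be expected, is left open there. It contains the simplest critical configuration, $x_i=i$. It also contains the standard examples of hyperuniform configurations \cite{TS}, such as perturbed lattices and the sine process.

\subsection{Main Results}

Our first result is that below $\gamma=1/3$ the growth exponent is $3/4$ and the limit is deterministic. The constant does not depend on the initial configuration.

\begin{theorem}\label{thm:lln}
Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] The deficit is bounded below and $F(x)=o(x^{1/3})$. This includes $x_i=i$, and every periodic configuration of density one.
\item[(b)] The initial configuration is the restriction to $(0,\infty)$ of a point process $\eta$ on $\mathbb R$ whose law is invariant under integer translations. For some $\gamma<1/3$, almost surely both $\eta((0,x])$ and $\eta((-x,0])$ are $x+O(x^\gamma)$ as $x\to\infty$.
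\end{enumerate}
Then almost surely the front does not explode, and
$$\frac{R_t}{t^{3/4}}\to\kappa_0:=\frac{2\sqrt2}{3}\pi^{3/4}\quad\textrm{as }t\to\infty.$$
\end{theorem}

Both cases follow from Theorem \ref{thm:general}, which also covers non-stationary data. Although the limit is deterministic, the growth is produced by noise. The motion of the particles opens up regions of positive deficit, which delay the front, and regions of negative deficit, which it crosses almost instantly.

To describe deficits of order $x^{1/3}$, let $Z$ be a standard Gaussian variable and set
\begin{equation}\label{Psi}
\Psi(m,t)=2\,\E\big(m+(t/\pi)^{1/4}Z\big)_+,\qquad m\in\mathbb R,\ t\geq0.
\end{equation}
We also define
$$a_c=\Big(\frac3{2\pi}\max_{u>0}u^3\,\E(Z-u)_+\Big)^{1/3}\approx0.364.$$
For $a>-a_c$, let $\kappa_a$ be the smallest positive solution of $\kappa\Psi(a\kappa^{1/3},1)=4/3$. This exists by Lemma \ref{lem:g}, and for $a=0$ it is the constant above. Our second result determines how large an initial surplus the noise can compensate.

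\begin{theorem}\label{thm:threshold}
The following statements hold.
\begin{enumerate}
\item[(i)] If $\limsup_{x\to\infty}F(x)/x^{1/3}<-a_c$, then the front explodes almost surely.
\item[(ii)] If $\liminf_{x\to\infty}F(x)/x^{1/3}>-a_c$, then with positive probability it does not explode.
\item[(iii)] If $F(x)/x^{1/3}\to a\in(-a_c,\infty)$, then $R_t/t^{3/4}\to\kappa_a$ with positive probability. If $a>0$, this probability is one.
\end{enumerate}
\end{theorem}

Finally, we identify the scaling limit at $\gamma=1/3$. We write
$$T(x)=\inf\{t\geq0:R_t\geq x\}$$
for the passage times of the front, and $\Rightarrow$ for convergence in distribution, locally uniformly on $[0,\infty)$.

\begin{theorem}\label{thm:cross}
Consider a sequence of random initial configurations with $\E(N^n(x))\leq Cx$ for all $n$ and all $x\geq1$. Suppose that $n^{-1/3}F^n(n\,\cdot)\Rightarrow f$, where $f$ is continuous. If the equation
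\begin{equation}\label{ode}
\theta(x)=\int_0^x\Psi(f(y),\theta(y))dy,\qquad x\geq0,
\end{equation}
almost surely has a unique solution, then $n^{-4/3}T^n(n\,\cdot)\Rightarrow\theta$.

Uniqueness holds when $f$ is a positive multiple of fractional Brownian motion with Hurst index $1/3$. In this case $\theta$ is a homeomorphism of $[0,\infty)$, and $(R^n_{n^{4/3}t}/n)_{t\geq0}\Rightarrow\theta^{-1}$.
\end{theorem}

The last limit is continuous, whereas for $\gamma>1/3$ the limiting front jumps across every interval on which $f$ is negative. We do not treat the boundary case $a=-a_c$, nor the fluctuations about the limit in Theorem \ref{thm:lln}.

\subsection{Related Literature}

The closest works are \cite{DT} and \cite{BFH}. Comparison of the front with a prescribed trajectory, and the use of absorbed particles which continue to move, are due to Dembo and Tsai. Blore, Flynn and Hambly \cite{BFH} obtained the $t^{2/3}$ limit for the Brownian model with Poisson initial data by comparing the front locally with straight lines. A line of speed $v$ absorbs about $1/(2v)$ more particles than currently lie behind it, and they weigh this gain against the deficit. This idea is the basis of our proof.

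In both papers the deficit can be replaced by its value at time zero. In our setting it is created by the dynamics, and it changes sign many times within each macroscopic interval. We therefore carry out the comparison below the diffusive length scale, for deterministic initial positions, and then average. The underlying $t^{1/4}$ fluctuations of the current of independent particles are classical, see \cite{Harris,Sep}. We are not aware of an earlier determination of the growth of the front for $\gamma\leq1/3$.

Below the critical density, the Brownian model was studied in \cite{MZ}, and its limit and fluctuations were found in \cite{BFH,BFH2}. For the Stefan problem itself we refer to \cite{BH,DNS,Munoz}. If the particles overrun by the front are discarded, one obtains one-dimensional multi-particle diffusion limited aggregation, studied in \cite{ENS,KS,Sly}. A mass preserving model in the plane was introduced in \cite{CPZ}.

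\subsection{Outline of the paper}

In Section \ref{sec:setup} we rewrite the model in terms of freely moving particles and give our assumptions on the initial data. In Section \ref{sec:approx} we state an approximate integral equation for $T$, from which all three theorems are deduced, and sketch its proof. Section \ref{sec:speed} contains the proof of Theorem \ref{thm:lln}, Section \ref{sec:threshold} that of Theorem \ref{thm:threshold}, and Section \ref{sec:cross} that of Theorem \ref{thm:cross}. The integral equation is proved in full in Section \ref{sec:proof}. Two elementary arguments are deferred to the appendix.

\section{Further details on the model}\label{sec:setup}

\subsection{Reformulation in terms of free particles}

Every particle eventually visits the origin, so $T(x)$ is almost surely finite. We have $T(x)=0$ for $x\leq0$ and $T(1)>0$, and the front explodes exactly when $T$ is bounded. Applying the jump rule in \eqref{model} to $k=\lfloor x\rfloor$ shows that, for real $x$,
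\begin{equation}\label{minimal}
R_{t^-}\leq x<R_t\quad\Longrightarrow\quad\#\{i\geq1:\tau_i<t\textrm{ or }Y^i_t\leq x\}>x.
\end{equation}
A first consequence is monotonicity in the initial data. The ordering of the labels plays no role here.

\begin{lemma}\label{lem:mono}
Suppose that $x_i'\leq x_i$ for all $i\geq1$, and that the two systems are driven by the same processes $X^i$. Then $R_t\leq R'_t$ for all $t$.
\end{lemma}

\begin{proof}
Otherwise there is a first time $t$ with $R_t>R'_t$, and $R_{t^-}\leq R'_t<\infty$. By \eqref{minimal}, more than $R'_t$ particles satisfy $\tau_i<t$ or $Y^i_t\leq R'_t$. Each of them has $\tau_i'\leq t$, which contradicts \eqref{balance} for $R'$.
\end{proof}

To remove the special role of the origin, we add a particle at $x_i=i$ for each integer $i\leq0$. These particles move independently of the others, have $\tau_i=0$, and do not affect $R$. All particles continue to move after absorption. We define the deficit at time $t$ by
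$$D_t(x)=x-\#\{i\geq1:Y^i_t\leq x\}+\#\{i\leq0:Y^i_t>x\}.$$
This field does not involve the front. We extend $F$ to $\mathbb R$ by $F=D_0$, so that $F(x)=x-\lfloor x\rfloor$ for $x<0$.

Let $\mathcal A\subset\Z$ contain every $i\leq0$. Splitting its elements according to their position at time $t$ gives
\begin{equation}\label{count}
\#\{i\in\mathcal A:i\geq1\}\leq x-D_t(x)+\#\{i\in\mathcal A:Y^i_t>x\},
\end{equation}
with equality if $\mathcal A$ contains every $i$ with $Y^i_t\leq x$. In particular, when $R_t<\infty$,
\begin{equation}\label{ghost}
D_t(R_t)=\#\{i\in\Z:\tau_i\leq t,\ Y^i_t>R_t\}\geq0.
\end{equation}

In both models $\E(e^{\alpha X_t})\leq e^{\alpha^2t}$ for $|\alpha|\leq1$. Doob's inequality with $\alpha=\pm1/(1+\sqrt t)$ therefore gives
\begin{equation}\label{tail}
\Prob\Big(\sup_{s\leq t}|X_s|\geq u(1+\sqrt t)\Big)\leq6e^{-u},\qquad t,u\geq0.
\end{equation}

\subsection{Assumptions on the initial configuration}

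We prove the $t^{3/4}$ law under the following conditions.
\begin{itemize}
\item (A1): $F(x)=o(x^{1/3})$ as $x\to\infty$.
\item (A2): There exist $\gamma\in[0,1/3)$, $C\geq1$ and positive integers $z_j\uparrow\infty$ such that
$$F(x)\geq-C(1+|x-z_j|)^\gamma\quad\textrm{for all $x$ and $j$}.$$
\end{itemize}

\begin{remark}
Under (A1), the limiting equation for the passage times is $\theta'=\Psi(0,\theta)$, whose right hand side is a multiple of $\theta^{1/4}$. Solutions started from zero are not unique, and $\theta\equiv0$ corresponds to a front which explodes or outruns the noise. Condition (A2) is used only to select the positive solution.
\end{remark}

\begin{proposition}\label{prop:examples}
Conditions (A1) and (A2) hold, almost surely, in cases (a) and (b) of Theorem \ref{thm:lln}. They also hold almost surely in the following case.
\begin{enumerate}
\item[(c)] For some $\gamma<1/3$, almost surely $F(x)=O(x^\gamma)$. Further, there are constants $c_n>0$ such that $F(n\,\cdot)/c_n\Rightarrow f$, where $f$ is continuous and almost surely takes a positive value.
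\end{enumerate}
\end{proposition}

The proof is given in Appendix \ref{app:examples}. Case (c) is the analogue for $\gamma<1/3$ of the setting of \cite{DT}, for a fixed initial law.

\begin{remark}
Case (b) includes the perturbed lattice $\{i+\xi_i\}_{i\in\Z}$ with i.i.d.\ integrable displacements. In the Brownian model it also includes the sine process. In both examples the number of points in an interval of length $x$ has mean $x+O(1)$ and variance $O(\log x)$, and is distributed as a sum of independent indicators (see \cite{HKPV} for this last property of the sine process). Bernstein's inequality and the Borel--Cantelli lemma then bound the deficit by $O(\log x)$.
\end{remark}

\section{A general approximation result}\label{sec:approx}

The function $\Psi$ in \eqref{Psi} is non-decreasing in both variables, and satisfies
\begin{gather}
\Psi(m,0)=2m_+,\qquad \Psi(0,t)=\sqrt2\,\pi^{-3/4}t^{1/4},\qquad\Psi(cm,c^4t)=c\Psi(m,t)\ \textrm{ for }c>0,\label{scaling}\\
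|\Psi(m,t)-\Psi(m',t')|\leq2|m-m'|+|t-t'|^{1/4}.\label{holder}
\end{gather}
We fix $\delta=1/100$ for the rest of the paper.

\begin{definition}
Let $z\geq0$ be an integer, let $n\geq1$ be real, and let $n^{1/3-\delta}\leq\omega\leq n^{1/3}$. The initial configuration is \emph{$(z,n,\omega)$-regular} if the following hold.
\begin{itemize}
\item (R1): $|F(x)|\leq n^{1/3+\delta}$ for $|x-z|\leq4n$.
\item (R2): $\big|\#\{i\in\Z:x_i\in I\}-|I|\big|\leq\omega$ for every interval $I\subset[z-4n,z+4n]$ of length $|I|\leq n^{5/6}$.
\item (R3): $\#\{i\in\Z:|x_i-z|\leq r\}\leq r^2$ for all $r\geq n$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:approx}
There are absolute constants $C_0$ and $n_0$ with the following property. Suppose that $n\geq n_0$ and that the initial configuration is $(z,n,\omega)$-regular. Then, on an event of probability at least $1-n^{-2}$, either $T(z)>n^{4/3}$ or
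\begin{equation}\label{approx}
\sup_{z\leq x\leq z+n}\Big|T(x)-T(z)-\int_z^x\Psi(F(y),T(y))dy\Big|\leq C_0n\omega.
\end{equation}
On the same event, for all integers $k\in[0,n^{4/3}]$ and $x\in[z,z+n]$,
\begin{equation}\label{Dbound}
|D_k(x)-F(x)|\leq C_0(\omega+k^{1/4}\log^2n).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:integral}
If $F(x)/x^{1/3}\to a\in\mathbb R$, then almost surely
\begin{equation}\label{integral}
T(x)=\int_0^x\Psi(ay^{1/3},T(y))dy+o(x^{4/3})\quad\textrm{as }x\to\infty.
\end{equation}
If $F(x)=ax^{1/3}+O(1)$, then the error is almost surely $O(x^{4/3-\delta})$.
\end{corollary}

\begin{proof}
The function $a(y_+)^{1/3}$ varies by at most $|a|n^{5/18}$ over an interval of length $n^{5/6}$. Hence, for large $n$, the configuration is $(0,n,\omega_n)$-regular with $\omega_n=o(n^{1/3})$. In the second case we may take $\omega_n=n^{1/3-\delta}$. Since $T(0)=0$, the Borel--Cantelli lemma shows that \eqref{approx} holds for all large integers $n$. We then replace $F(y)$ by $ay^{1/3}$ using \eqref{holder}.
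\end{proof}

\subsection{Sketch of the proof of Theorem \ref{thm:approx}}

We outline the argument here. The full proof, in Section \ref{sec:proof}, is independent of Sections \ref{sec:speed}--\ref{sec:cross}.

At a time $t$ of order $n^{4/3}$, the variable $D_t(x)$ is approximately Gaussian with mean $F(x)$ and variance $\sqrt{t/\pi}$. Three length scales are involved. The absorbed particles ahead of the front lie within a distance of order $n^{1/3}$ from it. The field $D_t$ decorrelates over a distance of order $n^{2/3}$. The front travels a distance of order $n$.

On a block of length $n^{1/2}$ the deficit is nearly equal to a constant $d$. Consider a line which takes time $p$ to travel unit distance. About $p/2$ of the particles that it has met lie ahead of it. By \eqref{count}, it absorbs more particles than it needs to sustain its motion if $p>2d_+$, and fewer if $p<2d$. In the first case the line cannot overtake the front, and in the second the front cannot overtake the line. The front therefore spends a time close to $2d_+$ per unit length in the block.

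We then combine blocks into intervals of length $n^{5/6}$. Such an interval is crossed so quickly that $D_t$ has no time to change, yet it contains many correlation lengths. The spatial average of $2(D_t)_+$ over it is therefore close to its expectation, which is approximately $\Psi(F,t)$.

\section{Asymptotic speed of the front}\label{sec:speed}

We define
$$b_-=\liminf_{x\to\infty}\frac{T(x)}{x^{4/3}},\qquad b_+=\limsup_{x\to\infty}\frac{T(x)}{x^{4/3}},\qquad g_a(b)=\frac34\Psi(a,b).$$
By \eqref{scaling}, substituting $T(y)=by^{4/3}$ into the integral in \eqref{integral} gives $g_a(b)x^{4/3}$. We first describe the fixed points of $g_a$.

\begin{lemma}\label{lem:g}
If $a<0$, then $g_a(b)\leq(a_c/|a|)^3b$ for all $b\geq0$. If $a>-a_c$, then $\{b>0:g_a(b)>b\}$ is a non-empty bounded interval $(b_a',b_a)$, and $g_a(b)<b$ for $b>b_a$. Further, $\kappa_a=b_a^{-3/4}$, and $b_a'=0$ when $a\geq0$.
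\end{lemma}

\begin{proof}
For $a\geq0$, the ratio $g_a(b)/b=\frac34b^{-3/4}\Psi(ab^{-1/4},1)$ decreases strictly from $\infty$ to $0$. For $a<0$, setting $u=|a|(b/\pi)^{-1/4}$ gives
$$\frac{g_a(b)}b=\frac3{2\pi|a|^3}\,u^3\,\E(Z-u)_+.$$
The function $\E(Z-u)_+$ is log-concave, being a twice integrated tail of the Gaussian density. Hence the right hand side is strictly log-concave in $u$. It tends to zero at $0$ and $\infty$, and its maximum is $(a_c/|a|)^3$. Finally, by \eqref{scaling}, $b=\kappa^{-4/3}$ is a fixed point of $g_a$ exactly when $\kappa\Psi(a\kappa^{1/3},1)=4/3$.
\end{proof}

\begin{lemma}\label{lem:limit}
Suppose that $F(x)/x^{1/3}\to a\in(-a_c,\infty)$. Almost surely on the event $\{b_->b_a'\}$, the front does not explode and $R_t/t^{3/4}\to\kappa_a$. If $a>0$, this event has probability one.
\end{lemma}

\begin{proof}
Since $T$ is non-decreasing, \eqref{integral} and \eqref{holder} give $T(x)\leq O(x^{4/3})+xT(x)^{1/4}$, so $b_+<\infty$. For any $\e>0$ we have $(b_--\e)_+y^{4/3}\leq T(y)\leq(b_++\e)y^{4/3}$ for all large $y$. Inserting these bounds into \eqref{integral} and letting $\e\downarrow0$ gives
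$$b_-\geq g_a(b_-),\qquad b_+\leq g_a(b_+).$$
By Lemma \ref{lem:g}, $b_+\leq b_a$, and $b_-\geq b_a$ whenever $b_->b_a'$. In that case $T(x)\sim b_ax^{4/3}$, and the claim follows from $T(R_t)\leq t<T(R_t+1)$. If $a>0$, then $b_-\geq g_a(0)>0=b_a'$.
\end{proof}

The next lemma shows that a front which is slow enough at one large scale is likely to remain so at all later scales.

\begin{lemma}\label{lem:persist}
Let $-a_c<a\leq0$. There exist $\e\in(0,1)$ and $n_1$, depending only on $a$, with the following property. Let $z\geq0$ be an integer and $n\geq n_1$. Suppose that, for every $m\geq n$, the initial configuration is $(z,m,\e m^{1/3})$-regular and $F(z+m)\geq(a-\e)m^{1/3}$. Then
$$\Prob(b_->b_a')\geq\Prob\big(T(z+n)\geq n^{4/3}\big)-\frac1n.$$
\end{lemma}

\begin{proof}
Fix $b\in(b_a',b_a)$. Then $b<g_a(b)\leq g_0(b)\leq b^{1/4}$, so $b<1$. Since $\Psi(a,b)>4b/3$, we may choose $\rho>1$ close to one, and then $\e$ small, such that $b\rho^{-4/3}>b_a'$ and
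\begin{equation}\label{rho}
b+(\rho-1)\Psi\big((a-\e)\rho^{1/3},b\big)-2C_0\e\rho^{4/3}\geq b\rho^{4/3}.
\end{equation}
We apply Theorem \ref{thm:approx} at each of the scales $\rho^jn$, $j\geq1$. For large $n$, the exceptional events have total probability at most $1/n$. Suppose that none of them occurs, and that $T(z+n)\geq n^{4/3}$.

We claim that $T(z+m)\geq bm^{4/3}$ for every $m=\rho^jn$, $j\geq0$. This holds for $m=n$. Suppose that it holds for $m$. If $T(z)>(\rho m)^{4/3}$, it holds for $\rho m$ because $b<1$. Otherwise we apply \eqref{approx} at the points $z+m$ and $z+\rho m$ to obtain
$$T(z+\rho m)\geq bm^{4/3}+(\rho-1)m\,\Psi\big((a-\e)(\rho m)^{1/3},bm^{4/3}\big)-2C_0\e(\rho m)^{4/3}.$$
By \eqref{scaling} and \eqref{rho}, this is at least $b(\rho m)^{4/3}$. The claim follows, and by monotonicity of $T$ it gives $b_-\geq b\rho^{-4/3}>b_a'$.
\end{proof}

To start this induction near one of the points $z_j$, it is enough to know that the front arrives there late.

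\begin{lemma}\label{lem:noexplosion}
Suppose that there exist $\gamma\in[0,1/3)$, $C\geq1$ and positive integers $z_j\uparrow\infty$ such that
\begin{equation}\label{twosided}
|F(x)|\leq C(1+|x-z_j|)^\gamma\quad\textrm{for all $x$ and $j$}.
\end{equation}
Then almost surely the front does not explode.
\end{lemma}

\begin{proof}
Fix $0<s<t$. Let $E_j$ be the event that at most $z_j$ of the particles $i\geq1$ visit $(-\infty,z_j]$ during $[s,t]$. Choose $K$ with $C(1+K)^\gamma\leq K$, and consider $j$ with $z_j>K$. Then $N(z_j-K)\leq z_j$, so $E_j$ occurs if no particle started above $z_j-K$ makes such a visit.

For each of these particles the probability $q_i$ of a visit is at most
$$q:=1-\Prob(X_r>K\textrm{ for all }r\in[s,t])<1.$$
By \eqref{twosided} there are $O(1+r)$ particles within distance $r$ of $z_j$, uniformly in $j$. Hence \eqref{tail} bounds $\sum_iq_i$ by a constant $C'$ independent of $j$, and
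$$\Prob(E_j)\geq\prod_i(1-q_i)\geq e^{-C'/(1-q)}.$$
Thus $E_j$ occurs infinitely often with positive probability. Any fixed particle makes a visit for all large $j$, so this event is unchanged by altering finitely many of the $X^i$. By Kolmogorov's zero-one law it has probability one.

Suppose that $T(1)>s$ and $T(z_j+1)\leq t$. Applying \eqref{minimal} at time $T(z_j+1)$, with $x=z_j$, produces more than $z_j$ particles which visit $(-\infty,z_j]$ during $[s,t]$. This is impossible on $E_j$. Therefore $\sup_xT(x)>t$ almost surely on $\{T(1)>s\}$. We conclude by letting $t\uparrow\infty$ and $s\downarrow0$.
\end{proof}

\begin{theorem}\label{thm:general}
Suppose that (A1) and (A2) hold. Then almost surely the front does not explode and $R_t/t^{3/4}\to\kappa_0$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:limit} with $a=0$, it suffices to show that $b_->0$ almost surely. Replacing $x_i$ by $x_i\wedge i$ can only decrease $T$, by Lemma \ref{lem:mono}. It replaces $F(x)$ by $F(x)\wedge(x-\lfloor x\rfloor)$. We may therefore assume that \eqref{twosided} holds.

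Since $\gamma<1/3$, for all large $n$ the hypotheses of Lemma \ref{lem:persist} hold with $a=0$ and $z=z_j$, simultaneously for all $j$. Hence
$$\Prob(b_->0)\geq\Prob\big(T(z_j)\geq n^{4/3}\big)-\frac1n.$$
By Lemma \ref{lem:noexplosion}, $T(z_j)\to\infty$ almost surely. We let $j\to\infty$ and then $n\to\infty$.
\end{proof}

Together with Proposition \ref{prop:examples}, this proves Theorem \ref{thm:lln}. The value of the constant follows from $\kappa_0\Psi(0,1)=4/3$ and \eqref{scaling}.

\section{The explosion threshold}\label{sec:threshold}

We first treat deficits which are asymptotic to $ax^{1/3}$, and then use monotonicity.

\begin{proposition}\label{prop:explode}
If $F(x)=ax^{1/3}+O(1)$ with $a<-a_c$, then the front explodes almost surely.
\end{proposition}

\begin{proof}
Set $q=(a_c/|a|)^3<1$. By Lemma \ref{lem:g} and \eqref{scaling}, $\Psi(ay^{1/3},t)\leq4qt/(3y)$. Corollary \ref{cor:integral} then gives an almost surely finite $K$ such that
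$$T(x)\leq Kx^{4/3-\delta}+\frac{4q}3\int_1^x\frac{T(y)}y\,dy\quad\textrm{for }x\geq1.$$
Choose $\beta<4/3$ larger than both $4q/3$ and $4/3-\delta$. The quantity $M(x)=\sup_{1\leq y\leq x}T(y)/y^\beta$ is finite and satisfies $M(x)\leq K+\frac{4q}{3\beta}M(x)$. Hence $T(x)=O(x^\beta)$.

Suppose that the front does not explode. For a large integer $k$, set $n=R_k$. Then $n$ is large and $k<T(n+1)=O(n^\beta)$. By the Borel--Cantelli lemma, \eqref{Dbound} holds with $z=0$ and $\omega=n^{1/3-\delta}$ for all large integers $n$. Therefore
$$D_k(R_k)\leq an^{1/3}+O\big(n^{1/3-\delta}+n^{\beta/4}\log^2n\big)<0,$$
which contradicts \eqref{ghost}.
\end{proof}

\begin{proposition}\label{prop:survive}
If $F(x)/x^{1/3}\to a\in(-a_c,0]$, then $R_t/t^{3/4}\to\kappa_a$ with positive probability.
\end{proposition}

\begin{proof}
We first move finitely many particles so as to delay the front. Let $\varphi\geq0$ be a Lipschitz function supported in $[1/4,1/2]$, with $\int\varphi=|a|+1$. For a large integer $n$, set
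$$\tilde x_i=x_i+\lfloor n^{1/3}\varphi(x_i/n)\rfloor,\qquad\textrm{so that}\qquad\tilde F(x)=F(x)+\#\{i:x_i\leq x<\tilde x_i\}.$$
We have $\tilde F=F$ outside $[n/4,n)$. For $x$ in this interval, only particles within $O(n^{1/3})$ of $x$ can be counted above, and each of these is displaced by $n^{1/3}\varphi(x/n)+O(1)$. The original configuration satisfies (R2) with $z=0$ and $\omega=o(n^{1/3})$. Hence, uniformly in $x$,
$$\tilde F(x)=F(x)+n^{1/3}\varphi(x/n)+o(n^{1/3}).$$
Over an interval of length $m^{5/6}$, the second term varies by $O(n^{1/3}(1\wedge m^{5/6}/n))=O(m^{5/18})$. For large $n$, the new configuration therefore satisfies the hypotheses of Lemma \ref{lem:persist} with $z=0$. It is also $(0,n,\omega_n)$-regular with $\omega_n=o(n^{1/3})$. Since $\Psi(m,t)\geq2m$, Theorem \ref{thm:approx} gives
$$\tilde T(n)\geq2\int_0^n\tilde F(y)dy-o(n^{4/3})\geq n^{4/3}$$
with probability at least $1-n^{-2}$. We fix a large $n$. By Lemmas \ref{lem:persist} and \ref{lem:limit}, $\tilde R_t/t^{3/4}\to\kappa_a$ with positive probability. As $\tilde T(1)>0$, there is an $s>0$ such that, with positive probability, this convergence holds and $\tilde T(1)>s$.

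We now return to the original configuration. The event $\{T(1)>s\}$ states that all particles $i\geq1$ remain positive during $[0,s]$. On this event $R$ is a function of the paths $(Y^i_t)_{t\geq s}$. The transition kernel of $X$ killed at the origin has a strictly positive density on the positive integers, or on $(0,\infty)$. Hence the law of $(Y^i_t)_{t\geq s}$, restricted to the event that this particle remains positive during $[0,s]$, changes to an equivalent measure when its starting point is moved. Only finitely many particles were moved, so the corresponding event for $R$ also has positive probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
Part (iii) follows from Lemma \ref{lem:limit} when $a>0$, and from Proposition \ref{prop:survive} otherwise.

For (i), choose $a<-a_c$ strictly above the upper limit. Then $N(i+ai^{1/3})\geq i$, and so $x_i\leq i+ai^{1/3}$, for all large $i$. Set $x_i'=\lceil i+ai^{1/3}\rceil$ for these $i$, and $x_i'=x_i$ for the others. The new deficit is $ax^{1/3}+O(1)$. By Proposition \ref{prop:explode} the front $R'$ explodes, and $R\geq R'$ by Lemma \ref{lem:mono}.

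For (ii), choose $a\in(-a_c,0)$ strictly below the lower limit. Then $x_i>i+ai^{1/3}\geq1$ for all large $i$. Set $x_i'=\lfloor i+ai^{1/3}\rfloor$ for these $i$, and $x_i'=x_i$ for the others. Now $R\leq R'$, and Proposition \ref{prop:survive} applies to $R'$.
\end{proof}

\section{The crossover case}\label{sec:cross}

We prove the two parts of Theorem \ref{thm:cross} in turn.

\subsection{Identification of the limit}

By Markov's inequality, applied to $N^n(2^jn)$ for $j\geq1$, condition (R3) with $z=0$ fails with probability $O(1/n)$. On this event we replace the configuration by $x_i=i$, which does not affect any limit in distribution. By the Skorokhod Representation Theorem, and by conditioning on the initial data, we may then assume that the configurations are deterministic and that $n^{-1/3}F^n(n\,\cdot)\to f$ locally uniformly.

Fix an integer $K\geq1$. Since $f$ is continuous and $f(0)=0$, for large $n$ the $n$th configuration is $(0,Kn,\omega_n)$-regular with $\omega_n=o(n^{1/3})$. Write $\theta_n(x)=n^{-4/3}T^n(nx)$. Theorem \ref{thm:approx}, the Borel--Cantelli lemma, \eqref{scaling} and \eqref{holder} show that almost surely
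$$\sup_{x\leq K}\Big|\theta_n(x)-\int_0^x\Psi(f(y),\theta_n(y))dy\Big|\to0.$$
In particular $\theta_n(K)\leq O(1)+K\theta_n(K)^{1/4}$, so $\theta_n(K)$ is bounded. The integrals above are then uniformly Lipschitz in $x$. By the Arzel\`a--Ascoli theorem and a diagonal argument in $K$, every subsequence of $(\theta_n)$ has a further subsequence which converges locally uniformly. Each limit solves \eqref{ode}. If the solution is unique, it follows that $\theta_n\to\theta$.

\subsection{Uniqueness for Gaussian data}

The function $\Psi$ is not Lipschitz at $t=0$, so uniqueness requires an argument. We combine monotonicity with a change of measure, in the spirit of \cite{GP}.

\begin{proposition}
Let $f$ be a positive multiple of fractional Brownian motion with Hurst index $1/3$. Almost surely \eqref{ode} has a unique solution, and this is a homeomorphism of $[0,\infty)$.
\end{proposition}

\begin{proof}
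For any continuous $f$, equation \eqref{ode} has a minimal solution $\theta_-[f]$, the increasing limit of the Picard iterates started from zero. It also has a maximal solution $\theta_+[f]$, the decreasing limit of the solutions with initial value $\e\downarrow0$. Both are global, by \eqref{holder}, and measurable in $f$.

Fix $x,\e>0$. By self-similarity there is a $K$ such that the event
$$A_r=\Big\{\sup_{y\leq2r}|f(y)|\leq Kr^{1/3}\Big\}$$
has probability at least $1-\e$ for every $r>0$. On $A_r$ we have
$$\theta_+[f](2r)\leq2r\big(2Kr^{1/3}+\theta_+[f](2r)^{1/4}\big),$$
so $\theta_+[f](2r)\leq K'r^{4/3}$ for some $K'>0$ depending only on $K$. Let $h\geq0$ be smooth and compactly supported in $(0,\infty)$, with $h\geq K+K'$ on $[1,2]$. Set $h_r(y)=r^{1/3}h(y/r)$. On $A_r$,
$$\theta_-[f+h_r](2r)\geq2\int_r^{2r}(f+h_r)_+dy\geq2K'r^{4/3}>\theta_+[f](2r).$$
Since $\Psi$ is non-decreasing in both variables, the difference between these two solutions cannot decrease while it is positive. Hence
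\begin{equation}\label{overtake}
\Prob\big(\theta_-[f+h_r](x)\geq\theta_+[f](x)\big)\geq1-\e\quad\textrm{for }2r\leq x.
\end{equation}

Since $h(0)=0$ and $\int|\hat h(\xi)|^2|\xi|^{5/3}d\xi<\infty$, the spectral representation of $f$ shows that $h$ belongs to its Cameron--Martin space. By self-similarity, all the $h_r$ have the same Cameron--Martin norm. The law of $f+h_r$ therefore has a density with respect to the law of $f$, whose $L^2$ norm $\Lambda$ does not depend on $r$. For a bounded measurable functional $\Xi$ and a bounded continuous functional $\Xi'$, the Cauchy--Schwarz inequality gives
$$\E|\Xi(f+h_r)-\Xi(f)|\leq(\Lambda+1)\|\Xi(f)-\Xi'(f)\|_2+\E|\Xi'(f+h_r)-\Xi'(f)|.$$
The first term can be made arbitrarily small by the choice of $\Xi'$. The second tends to zero as $r\downarrow0$, since $h_r\to0$ uniformly. Taking $\Xi(f)=\arctan\theta_-[f](x)$, we find that $\theta_-[f+h_r](x)\to\theta_-[f](x)$ in probability. By \eqref{overtake}, $\theta_-[f](x)=\theta_+[f](x)$ with probability at least $1-\e$. Letting $\e\downarrow0$ and taking all rational $x$ proves uniqueness.

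Almost surely $f$ takes positive values arbitrarily close to the origin. Hence $\theta>0$ on $(0,\infty)$, and so $\theta'=\Psi(f,\theta)>0$ there. Finally, $\theta(x)\geq2\int_0^xf_+$, and the right hand side has the law of $2x^{4/3}\int_0^1f_+$. Thus $\theta$ is almost surely unbounded.
\end{proof}

Locally uniform convergence of non-decreasing functions to a homeomorphism implies that of their generalised inverses. This completes the proof of Theorem \ref{thm:cross}.

\section{Proof of the general approximation result}\label{sec:proof}

Throughout this section the initial configuration is $(z,n,\omega)$-regular, $n$ is larger than an absolute constant, and implied constants are absolute. We set
\begin{gather*}
\lambda=\log^2n,\qquad p_*=\lceil10n^{1/3+\delta}\rceil,\qquad t_*=n^{4/3+2\delta},\\
\ell=\lceil n^{2/5}\rceil,\qquad L=\lceil n^{1/2}\rceil,\qquad J=L\lfloor n^{5/6}/L\rfloor.
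\end{gather*}
Here $p_*$ bounds the inverse speeds of our lines, $t_*$ is the time horizon, and $\ell$ is the initial distance between a line and the front. The comparison is made on blocks of length $L$, and the averaging on intervals of length $J$. Writing $A\ll B$ when $A/B$ is bounded by a fixed negative power of $n$, we have
\begin{equation}\label{scales}
\begin{gathered}
\lambda^2p_*\ll\ell,\qquad p_*\ell\ll\omega L,\qquad\lambda L^{1/2}+\lambda(p_*J)^{1/4}\ll\omega,\qquad p_*J\ll n\omega,\\
\omega+\lambda t_*^{1/4}\ll p_*,\qquad np_*\ll t_*,\qquad\lambda t_*^{1/2}\ll J,\qquad(t_*/J)^{1/2}\leq n^{-1/20}\omega.
\end{gathered}
\end{equation}
Let $\mathcal G$ be the set of rationals in $[z-2n,z+2n]$ with denominator at most $p_*$. Its cardinality is polynomial in $n$.

\subsection{Estimates for the free particles}

We use three standard results, each of which extends to countable families by approximation.
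\begin{itemize}
\item Let $S$ be a sum of independent variables with values in $[-1,1]$, whose second moments sum to $v$. Bernstein's inequality gives
\begin{equation}\label{bernstein}
\Prob\big(|S-\E S|>\lambda(1+\sqrt v)\big)\leq2e^{-\lambda/4}.
\end{equation}
\item Let $\xi_i$ be independent and centred, with $\sigma^2=\sum_i\E(\xi_i^2)\in(0,\infty)$. By the $L^1$ Berry--Esseen bound \cite[Chapter 4]{CGS}, for every $1$-Lipschitz $\phi$,
\begin{equation}\label{clt}
\Big|\E\,\phi\Big(\sum_i\xi_i\Big)-\E\,\phi(\sigma Z)\Big|\leq\frac C{\sigma^2}\sum_i\E|\xi_i|^3.
\end{equation}
\item Let $S\in L^q$, $q\geq2$, be a function of independent variables, and let $S^{(i)}$ be obtained by resampling the $i$th variable. The $i$th Doob martingale difference of $S$ is a conditional expectation of $S-S^{(i)}$. Burkholder's inequality \cite{Burk} and Minkowski's inequality therefore give
\begin{equation}\label{burk}
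\|S-\E S\|_q^2\leq C_q\sum_i\|S-S^{(i)}\|_q^2.
\end{equation}
\end{itemize}

All of the means and variances that we need are computed from the following observation.

\begin{lemma}\label{lem:mean}
Let $X,X'$ be independent copies of the motion, and set $\rho=L+\sup_{t\leq t_*}(|X_t|+|X'_t|)$. If $y\in\mathcal G$ and $I\subset[y-\rho,y+\rho]$ is a random interval, then
$$\E\big|\#\{i\in\Z:x_i\in I\}-|I|\big|\leq2\omega.$$
\end{lemma}

\begin{proof}
If $\rho\leq J/2$, the difference is at most $\omega$ by (R2). In any case it is $O((n+\rho)^2)$ by (R3). By \eqref{tail} and \eqref{scales}, $\Prob(\rho>J/2)$ decays faster than any power of $n$, while $\E(\rho^4)=O(n^4)$. The result follows from the Cauchy--Schwarz inequality.
\end{proof}

We count the particles which have recently met a line of speed $1/p$, and are now ahead of it, by
$$G_k(y,p)=\#\Big\{i\in\Z:\ Y^i_k>y,\textrm{ and }Y^i_s\leq y-\frac{k-s}p\textrm{ for some }s\in[(k-\ell p)_+,k]\Big\}.$$

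\begin{proposition}\label{prop:good}
There is an absolute constant $C_1\geq1$ such that, with probability at least $1-n^{-2}$, the following hold for all $y,y'\in\mathcal G$ and all integers $k,k'\in[0,t_*]$ and $p\in[\omega,p_*]$.
\begin{enumerate}
\item[(i)] If $|y-y'|\leq L$, then $|D_k(y)-D_{k'}(y')|\leq C_1(\omega+\lambda|k-k'|^{1/4})$.
\item[(ii)] $G_k(y,p)\leq p/2+C_1\omega$. If $k\geq\ell p$, then also $G_k(y,p)\geq p/2-C_1\omega$.
\item[(iii)] If $y$ is an integer in $[z,z+n]$, then
$$\Big|\frac2J\sum_{j=0}^{J-1}D_k(y+j)_+-\Psi(F(y),k)\Big|\leq C_1\omega.$$
\item[(iv)] If $i\in\Z$, $0\leq s\leq k$ and $Y^i_s\leq y<Y^i_k$, then $Y^i_k-Y^i_s\leq\lambda(1+\sqrt{k-s})$.
\end{enumerate}
\end{proposition}

\begin{proof}
We show that each statement fails, for some choice of the parameters, with probability $o(n^{-2})$.

\underline{Statement (i):} We have
$$D_k(y)-D_{k'}(y')=y-y'-\sum_{i\in\Z}\big(\ind_{\{x_i\leq y-X^i_k\}}-\ind_{\{x_i\leq y'-X^i_{k'}\}}\big).$$
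The summands are independent. To add up their means or their second moments, we may replace every $X^i$ by a single copy $X$. Set $V=y-X_k$ and $V'=y'-X_{k'}$, and apply Lemma \ref{lem:mean} to $(V\wedge V',V\vee V']$. The means sum to $\E(V-V')+O(\omega)=y-y'+O(\omega)$. The second moments sum to at most
$$\E|V-V'|+2\omega\leq L+|k-k'|^{1/2}+2\omega.$$
We conclude by \eqref{bernstein}, \eqref{scales} and a union bound over polynomially many parameters.

\underline{Statement (ii):} The variable $G_k(y,p)$ is a sum of independent indicators. When every $X^i$ is replaced by $X$, it counts the initial points in an interval with left endpoint $y-X_k$ and length
$$\sup_{0\leq r\leq k\wedge\ell p}(X_k-X_{k-r}-r/p).$$
The right endpoint is at most $y+\sup_{s\leq k}|X_s|$, so Lemma \ref{lem:mean} applies. By time reversal, the length has the law of $\sup_{r\leq k\wedge\ell p}(X_r-r/p)$. By Lemma \ref{lem:line} and \eqref{scales}, its mean is at most $p/2+O(1)$, and equals $p/2+O(1)$ when $k\geq\ell p$. We conclude by \eqref{bernstein} as before.

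\underline{Statement (iii):} Let $u\in[y,y+J]$ be an integer. The computation for (i), with $k'=0$, together with (R2), gives $\E D_k(u)=F(y)+O(\omega)$. The variance of $D_k(u)$ is $\sigma^2=\sum_iq_i(1-q_i)$, where $q_i=\Prob(x_i\leq u-X_k)$. Now $2q_i(1-q_i)$ is the probability that $x_i$ lies in the half open interval between $u-X_k$ and $u-X'_k$. By Lemma \ref{lem:mean},
$$\sigma^2=\tfrac12\E|X_k-X_k'|+O(\omega)=\sqrt{k/\pi}+O(\omega).$$
For the last step we applied \eqref{clt} to the unit time increments of $X-X'$. Hence $\sigma=(k/\pi)^{1/4}+O(\sqrt\omega)$. For centred indicators the right hand side of \eqref{clt} is bounded by a constant, so
$$2\E\big(D_k(u)_+\big)=\Psi(F(y),k)+O(\omega).$$
This also holds, trivially, when $k=0$.

It remains to show that $S=\sum_{j<J}D_k(y+j)_+$ is concentrated. Resampling $X^i$ changes $D_k$ by one between the old and new positions of particle $i$, and nowhere else. By (R2) there are $O(J)$ particles with $|x_i-y|\leq2J$. For each of them \eqref{tail} gives $\|S-S^{(i)}\|_q\leq C_q\sqrt{t_*}$. For any other particle $|S-S^{(i)}|\leq J$, and $S=S^{(i)}$ unless one of the two displacements is at least $|x_i-y|/2$. This has probability at most $12\exp(-|x_i-y|/(4\sqrt{t_*}))$. By (R3) and \eqref{scales}, these particles contribute $o(1)$ to the sum in \eqref{burk}. Thus $\|S-\E S\|_q\leq C_q\sqrt{Jt_*}$. Taking $q=120$ and using the last bound in \eqref{scales}, we obtain
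$$\Prob(|S-\E S|>J\omega)=O(n^{-6}).$$
There are at most $n^3$ pairs $(k,y)$, so a union bound applies.

\underline{Statement (iv):} By \eqref{tail} and (R3), with probability $1-o(n^{-2})$ no particle with $|x_i-z|>4n$ moves further than $|x_i-z|/4$ by time $t_*$. Such particles then cross no point of $\mathcal G$. There are at most $16n^2$ other particles. By \eqref{tail}, with probability $1-o(n^{-2})$ each of them satisfies
$$\sup_{j\leq r\leq k}|X^i_r-X^i_j|\leq\frac\lambda4(1+\sqrt{k-j})$$
for all integers $0\leq j\leq k\leq t_*$. Taking $j=\lfloor s\rfloor$ gives the statement.
\end{proof}

From now on we work on the event of Proposition \ref{prop:good}, and the argument is deterministic. Statement (i), with $y'=y$ and $k'=0$, gives \eqref{Dbound}. Together with (R1) and \eqref{scales}, it also gives
\begin{equation}\label{Dcrude}
|D_k(y)|\leq p_*/5\quad\textrm{for all $y\in\mathcal G$ and all integers }k\in[0,t_*].
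\end{equation}
To prove \eqref{approx} we may assume that $T(z)\leq n^{4/3}$.

\subsection{Comparison with linear barriers}

We first show that a line which absorbs more particles than it needs stays behind the front.

\begin{lemma}\label{lem:lower}
Let $x\leq y$ be integers in $\mathcal G$, and let $p\in[\omega,p_*]$ be an integer. Set $t_0=\lceil T(x)\rceil$ and $t_1=t_0+p(y-x+\ell)$. Suppose that $t_1\leq t_*$, and that
$$D_k(u)\leq p/2-C_1\omega-1$$
for all integers $k\in[t_0,t_1]$ and all $u\in\mathcal G\cap[x,y]$. Then $T(y)\leq t_1$.
\end{lemma}

\begin{proof}
Let $l_t=x-\ell+(t-t_0)/p$, so that $l_{t_1}=y$. On $[t_0,t_0+\ell p]$ we have $R\geq x\geq l$. Suppose that $R\geq l$ on $[t_0,k]$, for an integer $k$ with $t_0+\ell p\leq k<t_1$. Then $l_k\in\mathcal G\cap[x,y]$. Every particle with $Y^i_k\leq l_k$ has been absorbed by time $k$, and so has every particle counted by $G_k(l_k,p)$. If $R_k<\infty$, then \eqref{balance} and the case of equality in \eqref{count} give
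$$R_k\geq l_k-D_k(l_k)+G_k(l_k,p)\geq l_k+1\geq l_{k+1},$$
where we used Proposition \ref{prop:good}(ii). If $R_k=\infty$ the same bound is immediate. Hence $R\geq l$ on $[t_0,k+1]$. By induction, $R_{t_1}\geq y$.
\end{proof}

By \eqref{Dcrude}, the hypothesis on $D$ always holds for $p=p_*$. Taking $x=z$ and using $np_*\ll t_*$, we see that $T(y)\leq t_*/2$ for every integer $y\in\mathcal G$. The condition $t_1\leq t_*$ is then automatic, and we obtain
\begin{equation}\label{apriori}
T(y)-T(x)\leq1+p_*(y-x+\ell)\quad\textrm{for all integers $x\leq y$ in }\mathcal G.
\end{equation}
This lower bound on the speed is needed for the opposite comparison. Our blocks are much shorter than the distance a particle travels by time $t_*$, so we must check that particles absorbed in earlier blocks have been left behind.

\begin{lemma}\label{lem:upper}
Let $x\in[z,z+n]$ and $p\in[\omega,p_*]$ be integers. Set $t_0=\lfloor T(x)\rfloor$ and $t_1=t_0+p(L-\ell-1)$. Suppose that
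$$D_k(u)\geq p/2+C_1\omega+1$$
for all integers $k\in[t_0,t_1]$ and all $u\in\mathcal G\cap[x,x+L]$. Then $T(x+L)\geq t_1$.
\end{lemma}

\begin{proof}
Note that $t_1\leq t_*$. Let $l_t=x+\ell+(t-t_0)/p$, so that $l_{t_1}=x+L-1$. It suffices to show that $R\leq l$ on $[t_0,t_1]$. If this fails, there is a first time $t\in[t_0,t_1]$ with $R_t>l_t$. Since $R_0=0$, and $R_s<x$ for $0\leq s<t_0$, we have $t>0$ and $R_{t^-}\leq l_t$. Set $k=\lceil t\rceil\leq t_1$, so that $l_k\in\mathcal G\cap[x,x+L]$, and define
$$\mathcal A=\{i\in\Z:\tau_i<t\textrm{ or }Y^i_t\leq l_t\}.$$
This set contains every $i\leq0$.

We claim that each $i\in\mathcal A$ with $Y^i_k>l_k$ is counted by $G_k(l_k,p)$. Let $s=\tau_i\wedge t$. If $s\geq t_0$ then $Y^i_s\leq l_s$, so the claim holds when also $s\geq k-\ell p$. We rule out the other possibilities.
\begin{itemize}
\item Suppose that $t_0\leq s<k-\ell p$, and set $d=l_k-l_s$. Then $d\geq\ell$ and $k-s=pd\leq p_*d$.
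\item Suppose that $s<t_0$ and $R_s\geq z-2n$, and set $d=l_k-R_s$. Since $R_s<x$, we have $d\geq\ell$. As $T(R_s)\leq s$, the bound \eqref{apriori} gives
$$k-s\leq(k-t_0)+T(x)-T(R_s)\leq p(l_k-x-\ell)+1+p_*(x-R_s+\ell)\leq1+p_*d.$$
\item Suppose that $s<t_0$ and $R_s<z-2n$, and again set $d=l_k-R_s$. Then $d\geq2n$ and $k-s\leq t_*$.
\end{itemize}
In all three cases $Y^i_s\leq l_k-d$, so $Y^i_k-Y^i_s>d$. In all three cases \eqref{scales} also gives $\lambda(1+\sqrt{k-s})<d$. This contradicts Proposition \ref{prop:good}(iv), and proves the claim.

Applying \eqref{minimal}, then \eqref{count} at time $k$, and then Proposition \ref{prop:good}(ii), we obtain
$$l_t<\#\{i\in\mathcal A:i\geq1\}\leq l_k-D_k(l_k)+G_k(l_k,p)\leq l_k-1\leq l_t,$$
which is impossible.
\end{proof}

\subsection{Averaging over blocks}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Let $y$ be an integer with $[y,y+J]\subset[z,z+n]$, and set $k_0=\lfloor T(y)\rfloor$. We divide $[y,y+J]$ into blocks of length $L$, and consider one such block $[x,x+L]$. By \eqref{apriori}, all times used in applying Lemmas \ref{lem:lower} and \ref{lem:upper} to this block lie in $[k_0,k_0+2p_*J]\subset[0,t_*]$. For integers $k$ in this range and $u\in\mathcal G\cap[x,x+L]$, Proposition \ref{prop:good}(i) and \eqref{scales} give
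\begin{equation}\label{frozen}
|D_k(u)-D_{k_0}(x)|\leq2C_1\omega.
\end{equation}

Write $d=D_{k_0}(x)_+$. The integer $p=\lceil2d+8C_1\omega\rceil$ lies in $[\omega,p_*]$ by \eqref{Dcrude}. By \eqref{frozen}, Lemma \ref{lem:lower} applies, and gives
$$T(x+L)-T(x)\leq1+p(L+\ell)\leq2dL+O(\omega L).$$
Here we used $p_*\ell\ll\omega L$. Next set $p'=\lfloor2d-8C_1\omega\rfloor$. If $p'\geq\omega$, then $d=D_{k_0}(x)$. By \eqref{frozen}, Lemma \ref{lem:upper} applies, and gives
$$T(x+L)-T(x)\geq p'(L-\ell-1)-1\geq2dL-O(\omega L).$$
If $p'<\omega$, then $d=O(\omega)$, and the same lower bound holds because $T$ is non-decreasing. Using \eqref{frozen} once more, we have shown that
$$T(x+L)-T(x)=2\sum_{j=0}^{L-1}D_{k_0}(x+j)_++O(\omega L).$$

We sum over the blocks. Proposition \ref{prop:good}(iii) holds simultaneously for all integer times, so it may be applied at the random time $k_0$. This gives
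$$T(y+J)-T(y)=J\Psi(F(y),k_0)+O(\omega J).$$
For $u\in[y,y+J]$ we have $|F(u)-F(y)|\leq\omega$ by (R2), and $|T(u)-k_0|\leq2p_*J$ by \eqref{apriori}. Hence \eqref{holder} and \eqref{scales} give
$$T(y+J)-T(y)=\int_y^{y+J}\Psi(F(u),T(u))du+O(\omega J).$$

Finally, for $x\in[z,z+n]$ we divide $[z,x]$ into at most $n/J$ intervals of length $J$ and one shorter interval. The former contribute an error $O(n\omega)$. On the latter, the increment of $T$ is $O(p_*J)$ by \eqref{apriori}. The same is true of the integral, since $\Psi(F,T)\leq2n^{1/3+\delta}+t_*^{1/4}\leq p_*$. As $p_*J\ll n\omega$, this proves \eqref{approx}.
\end{proof}

\appendix

\section{The maximum of the motion below a line}

For Brownian motion the following is the familiar mean $1/(2v)$, with $v=1/p$, which is used in \cite{BFH}.

\begin{lemma}\label{lem:line}
In both models,
$$\E\sup_{r\geq0}(X_r-r/p)=p/2+O(1)\quad\textrm{as }p\to\infty.$$
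For all large $p$ and all $\ell>0$, restricting the supremum to $r\leq\ell p$ lowers the expectation by at most $2pe^{-\ell/(4p)}$.
\end{lemma}

\begin{proof}
Write $W_r=X_r-r/p$, $M=\sup_{r\geq0}W_r$ and $\chi(\alpha)=\log\E(e^{\alpha X_1})$. Thus $\chi(\alpha)$ is $\alpha^2/2$ or $\cosh\alpha-1$. Let $\alpha>0$ solve $\chi(\alpha)=\alpha/p$. Then $1/\alpha=p/2+O(1/p)$, and in particular $\alpha\geq1/p$ for large $p$.

The process $e^{\alpha W_r}$ is a martingale which tends to zero, and the jumps of $W$ are at most one. Optional stopping at the first passage above $u\geq0$ gives
$$e^{-\alpha(u+1)}\leq\Prob(M>u)\leq e^{-\alpha u}.$$
Hence $1/\alpha-1\leq\E M\leq1/\alpha$, which is the first statement.

Since $\chi(\alpha/2)\leq\chi(\alpha)/4$, the process $e^{\alpha W_r/2}$ is a supermartingale with mean at most $e^{-\alpha r/(4p)}$. The maximal inequality gives
$$\Prob\Big(\sup_{r\geq\ell p}W_r>u\Big)\leq e^{-\alpha u/2-\alpha\ell/4}.$$
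Restricting the supremum lowers it by at most $(\sup_{r\geq\ell p}W_r)_+$. The mean of this variable is at most $(2/\alpha)e^{-\alpha\ell/4}\leq2pe^{-\ell/(4p)}$.
\end{proof}

\section{Proof deferred from Section \ref{sec:setup}}\label{app:examples}

\begin{proof}[Proof of Proposition \ref{prop:examples}]
Condition (A1) is immediate in each case, and so is (A2) in case (a). In the other two cases we may assume that $\gamma\geq0$.

For case (b) we use a form of the classical recurrence argument for cocycles, see \cite{Atk}. Define $\hat F(x)=x-\eta((0,x])$ for $x\geq0$, and $\hat F(x)=x+\eta((x,0])$ for $x<0$. Fix an integer $C\geq1$. Call an integer $z$ \emph{good} if
$$|\hat F(x)-\hat F(z)|\leq C(1+|x-z|)^\gamma\quad\textrm{for all }x\in\mathbb R.$$
Call $z$ \emph{last} if it is good and there is no good $z'>z$ with $\hat F(z')=\hat F(z)$. Both properties depend only on the configuration seen from $z$. Distinct last points carry distinct integer values of $\hat F$, so almost surely there are $O(n^\gamma)=o(n)$ of them in $[0,n]$. By stationarity and bounded convergence, a given integer is last with probability zero. Hence almost surely there are no last points, for any $C$.

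Almost surely the origin is good for some $C$. For this $C$ there are then infinitely many good $z>0$ with $\hat F(z)=0$. Since $F=\hat F$ on $[0,\infty)$ and $F\geq0$ on $(-\infty,0)$, these points satisfy (A2).

For case (c), fix $\e>0$. There is a $c\in(0,1/2)$ such that, with probability at least $1-\e$, $f$ is positive on $[(1-2c)u,(1+2c)u]$ for some $u\in[c,1/c]$. This is an open condition. By the Portmanteau Theorem and the reverse Fatou lemma, with probability at least $1-\e$ it is satisfied by $F(n\,\cdot)$ for infinitely many $n$. On this event there are integers $z_j\uparrow\infty$ such that $F(x)\geq0$ for $|x-z_j|\leq cz_j$. For all other $x\geq0$ we have $x\leq(1+1/c)|x-z_j|$, and so the bound $F(x)=O(x^\gamma)$ gives (A2). Since $\e$ was arbitrary, (A2) holds almost surely.
\end{proof}

\end{document}
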